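\documentclass{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\renewcommand{\k}{\mathbf k}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dl}{dl}
\DeclareMathOperator{\vdl}{vdl}
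\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Actions of solvable groups on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a variety of dimension $n$ in characteristic zero. We show that a finitely generated solvable group of automorphisms of $X$ is virtually of derived length at most $n+1$, and that an arbitrary solvable group of birational transformations of $X$ is virtually of derived length at most $2n$. Both bounds are optimal in every dimension. We combine the $p$-adic method with a height estimate, and deduce that an abelian group of large rank has a subgroup of bounded corank acting by translations along a fibration.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A bound for solvable groups of automorphisms}

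\paragraph{Nilpotent groups.--} Write $G'=G^{(1)},G^{(2)},\dots$ for the derived subgroups of a group $G$, and $\dl(G)$ for its derived length. The \emph{virtual derived length} $\vdl(G)$ is the least derived length of a subgroup of finite index. Our starting point is the following result, whose proof rests on the $p$-adic method of Cantat and Xie \cite{CX}.

\begin{thm}[Abboud \cite{Abb}]\label{Abboud}
If a finitely generated nilpotent group $H$ acts faithfully by automorphisms on a quasi-projective variety $X$ in characteristic zero, then $\vdl(H)\leq\dim X$.
\end{thm}

\paragraph{Solvable groups.--} Our first result is the optimal bound when ``nilpotent'' is replaced by ``solvable''.

\begin{bigtheorem}\label{ThmA}
Let $X$ be a variety of dimension $n$ over a field of characteristic zero. If $G$ is a finitely generated solvable subgroup of $\Aut(X)$, then
\[ \vdl(G)\leq n+1. \]
For every $n\geq1$, equality holds for some such subgroup of $\Aut(\A^n_\Q)$.
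\end{bigtheorem}

This bound was known for polycyclic groups, as a consequence of Theorem \ref{Abboud} (see \cite{Gol}). Cantat, Kraft, Regeta and van Santen proved $\dl(G)\leq n+1$ for \emph{connected} solvable groups \cite{CKRvS}. Neither result applies to groups such as iterated wreath products of $\Z$. The $p$-adic method alone cannot give Theorem \ref{ThmA}, because solvable Lie algebras of analytic vector fields can have derived length $2n$ (see \cite{ET} and \S\ref{SecOpt}).

\begin{rmq}\label{RmqEll}
Let $\ell(G)$ be the least number of abelian factors in a finite subnormal series of $G$ whose other factors are torsion groups. We prove $\ell(G)\leq n+1$ for \emph{every} solvable subgroup of $\Aut(X)$. Finite generation is used only to pass from $\ell$ to $\vdl$, and we do not know whether it can be removed from Theorem \ref{ThmA}.
\end{rmq}

\subsection{A bound for solvable groups of birational transformations}

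For birational transformations we obtain the optimal bound with no hypothesis on the solvable group.

\begin{bigtheorem}\label{ThmB}
Let $X$ be an irreducible variety of dimension $n$ over a field of characteristic zero. If $G$ is any solvable subgroup of $\Bir(X)$, then
\[ \vdl(G)\leq 2n. \]
For every $n\geq 1$, equality holds for some finitely generated solvable subgroup of $\Bir(\PP^n_\Q)$.
\end{bigtheorem}

Regeta, Urech and van Santen proved $\dl(G)\leq 2n$ for connected solvable groups \cite{RUvS}. Golota recently extended Theorem \ref{Abboud} to $\Bir(X)$, and deduced $\vdl(G)\leq n+1$ for polycyclic groups \cite{Gol}. For solvable subgroups of $\Bir(\PP^2)$, the derived length was bounded by $8$ by Urech \cite{Ure} and by $5$ by Furter and Hed\'en \cite{FH}.

\paragraph{A structure theorem.--} Both bounds follow by induction on the dimension from the next result. Roughly, a \emph{torsor structure} for $G$ is an invariant rational fibration whose generic fibre is a torsor under a commutative algebraic group of positive dimension normalized by $G$; see Definition \ref{DefTorsor}.

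\begin{bigtheorem}\label{ThmC}
Let $X$ be an irreducible variety of dimension $n$ over an algebraically closed field of characteristic zero. Let $G\subset\Bir(X)$ be solvable, and let $T$ be its largest torsion normal subgroup. If $G$ has no torsor structure, then $G$ has a normal subgroup $G_1\supset T$ of finite index such that $D=(G_1/T)'$ is a torsion-free nilpotent group of finite rank, with $\dl(D)\leq n$.
\end{bigtheorem}

Section \ref{SecPadic} sets up the $p$-adic method for birational actions of nilpotent groups. It combines Cornulier's regularization argument \cite{Cor} with Hrushovski's theorem, used as in \cite{Ame}. Section \ref{SecAb} treats abelian groups of large rank. Its first step is a growth estimate for $\Z^r$. For a single map, estimates of this kind are due to Hu \cite{Hu} for degrees and to Hu and Song \cite{HS} for heights; their framework also rests on the Hodge index theorem and Ptolemy's inequality. The use of successive eigenclasses goes back to Dinh and Sibony \cite{DS}. We then apply the determinant method of Bombieri and Pila \cite{BP} and a zero estimate in the manner of Masser and W\"ustholz \cite{MW}. Theorem \ref{ThmC} is proved in Section \ref{SecStr}, and Theorems \ref{ThmA} and \ref{ThmB} in Section \ref{SecBounds}.

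\section{$p$-adic analysis}\label{SecPadic}

\subsection{Preliminaries}

\paragraph{Groups.--} The invariant $\ell$ of Remark \ref{RmqEll} does not increase on passing to subgroups or quotients. It is subadditive in extensions and is unchanged on passing to a subgroup of finite index. For a subgroup of a finite product, $\ell$ and $\vdl$ are at most their maxima over the projections. Extending scalars and passing to the stabilizer of the irreducible components, we may therefore assume that the ground field $\k$ is algebraically closed and that $X$ is irreducible. We put $K=\k(X)$ and identify $\Bir(X)$ with $\Aut(K/\k)$.

\emph{Rank} means torsion-free rank, and the \emph{corank} of a subgroup is the difference of the ranks. A torsion-free nilpotent group of finite rank has the same derived length as its Mal'cev Lie algebra, hence as its subgroups of full rank.

\paragraph{Invariants.--} For $B\subset\Aut(K/\k)$ put $o(B)=\trdeg(K/K^B)$. This number depends only on the commensurability class of $B$, and vanishes if and only if $B$ is finite. By Artin's lemma, if $f_1,\dots,f_Q\in K$ are linearly independent over $K^B$, the matrix $(b(f_l))_{b\in B,\,l\leq Q}$ has rank $Q$. So $o(B)$ is the dimension of the Zariski closure of the orbit of the generic point. In particular it is unchanged by extension of the ground field.

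We call $B$ \emph{relatively bounded} if there is a field $F$ with $\k\subset F\subset K^B$ such that the elements of $B$ have bounded degree as birational transformations of a projective model of $K$ over $F$. They then have bounded degree over any larger subfield of $K^B$.

\paragraph{Finite subgroups.--} We use the following results in characteristic zero.

\begin{thm}\label{Finite}
\begin{enumerate}
\item \textup{(\cite[Theorem 1.4]{PS} with \cite{Bir})} The finite groups of birational transformations of a variety over a finitely generated field have bounded order.
\item \textup{(\cite[Theorem 15]{Gu1}, \cite{Gu2})} There is a constant $c(X)$ such that every finite subgroup of $\Bir(X)$ is generated by $c(X)$ elements, and has a nilpotent subgroup of class $\leq2$ and index $\leq c(X)$.
\item \textup{(\cite{Pop})} If $X$ is a surface which is not birational to the product of $\PP^1$ and an elliptic curve, this last subgroup can be taken abelian.
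\end{enumerate}
\end{thm}

\subsection{Periodic points}

A finitely generated subgroup of $\Bir(X)$ is defined over a finitely generated subfield $\k_0\subset\k$. When dealing with such a group we replace $\k$ by $\k_0$. Thus, in the rest of this section, $K$ is finitely generated over $\Q$, the subfield $\k_0$ is algebraically closed in $K$, and $n=\trdeg(K/\k_0)\geq1$.

A \emph{model} is a smooth morphism $\mathcal X\to\mathcal B$ with geometrically irreducible fibres, between integral separated schemes, smooth and of finite type over $\Z[1/2]$, with function fields $K$ and $\k_0$. Let $\Gamma\subset\Aut(K/\k_0)$. A closed point $y\in\mathcal X$ is \emph{periodic} if a finite index subgroup of $\Gamma$ preserves the local ring $\mathcal O_y\subset K$.

We call $\Gamma$ \emph{regularly induced} if $K$ embeds in the function field of an integral scheme $\mathcal Z$ of finite type over $\Z$ in such a way that every element of $\Gamma$ is the restriction of an automorphism of $\mathcal Z$. This condition does not involve $\k_0$. By spreading out, it holds when $\Gamma$ is finitely generated and comes from automorphisms of a variety dominating $X$.

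\begin{prop}\label{Periodic}
Let $\Gamma\subset\Aut(K/\k_0)$ be finitely generated, and fix a model.
\begin{enumerate}
\item If $\Gamma$ is regularly induced, it has a periodic point whose residue field is a prime field.
\item If $\Gamma$ is nilpotent, it has a periodic point.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a nonempty affine open subset of $\mathcal Z$ that maps flatly to $\mathcal X$. Its coordinate ring embeds in some $\Z_p$ by Lech's theorem \cite{Lech}, so it has an $\F_p$-point $z$. The stabilizer of $z$ has finite index, since $\mathcal Z(\F_p)$ is finite. The image $y$ of $z$ is periodic because $\mathcal O_y=K\cap\mathcal O_z$, by faithful flatness.

(2) Let $Y$ be the fibre over a general closed point of $\mathcal B$. The generators of $\Gamma$, hence all its elements, preserve the local ring of $\mathcal X$ at the generic point of $Y$. Identify each point of $Y$ with its local ring in $\mathcal X$, a subring of $K$, and put $\widehat Y=\bigcup_{g\in\Gamma}gY$. The translates $gY$ are glued along dense open subsets. So $\widehat Y$ is an irreducible, locally noetherian space, on which $\Gamma$ acts by homeomorphisms preserving residue fields. The dimension of a point is the transcendence degree of its residue field. Call the orbit of a non-generic point \emph{thin} if its stabilizers have corank $\leq1$ in $\Gamma$.

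By descending induction on $i$, we construct a nonempty quasi-compact open set $O\subset\widehat Y$ and a set $\Theta$, the union of the closures of the points of finitely many thin orbits, such that the points of $O\setminus\Theta$ of dimension $\geq i$ form a $\Gamma$-stable set. For $i=n$ take $O=Y$ and $\Theta=\emptyset$.

Suppose this is done for $i+1$, and let $\Sigma$ be the set of points of $O\setminus\Theta$ of dimension $i$. For $g\in\Gamma$, the set $O\setminus gO$ is closed in $O$, and its components of dimension $>i$ lie in $\Theta$. Hence $\Sigma\triangle g\Sigma$ is finite. As $\Gamma$ is finitely generated, only finitely many orbits meet both $\Sigma$ and its complement. Add the thin ones to $\Theta$.

Let $\omega$ be one of the others. A subgroup of infinite index in $\Gamma$ is killed by a surjection $\chi\colon\Gamma\to\Z$. Applying this to a stabilizer, we split $\omega$ into orbits $\omega_j$ ($j\in\Z$) of $\ker\chi$, all infinite because $\omega$ is not thin. Since $\ker\chi$ is finitely generated, almost every $\omega_j$ is contained in $\Sigma$ or disjoint from it. An element with $\chi=1$ shifts the $\omega_j$ and changes $\Sigma$ by a finite set. So $\Sigma\cap\omega$ is finite or cofinite in $\omega$. First add finitely many translates of $O$ to $O$, so as to cover the orbits of the cofinite kind. This changes $\Sigma$ by a finite set, within the same orbits. Then remove from $O$ the closures of the finitely many points of $\Sigma$ in orbits of the finite kind. Points of dimension $>i$ outside $\Theta$ are not affected, so the induction is complete.

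Now $O\setminus\Theta$ is $\Gamma$-stable. Each infinite thin orbit defines a surjection $\chi\colon\Gamma\to\Z$ whose kernel contains the stabilizers with finite index. Choose $h\in\Gamma$ outside the finitely many kernels that occur. Then $\Theta=\bigcup_{j\in\Z}h^j\Theta_0$ for a proper closed subset $\Theta_0$.

Hrushovski's theorem \cite{Hr,Var} states that if $U$ is a dense open subset of a geometrically irreducible variety over $\F_q$, and $h$ is a dominant morphism from $U$ to this variety, then $h(u)=\mathrm{Frob}_q^m(u)$ for some $m\geq1$ and $u\in U(\overline\F_q)$. It provides a closed point $y\in (Y\cap O)\setminus\Theta_0$ fixed by $h$. Then $y\notin\Theta$, so $\Gamma y\subset O$. This orbit is finite, because $O$ has finitely many points with a given finite residue field.
\end{proof}

\subsection{Charts and vector fields}

Let $y$ be a periodic point, $p\geq3$ its residue characteristic, and $W$ the ring of Witt vectors of its residue field. Choose $t_1,\dots,t_e\in\k_0$ and $x_1,\dots,x_n\in K$ such that $(p,pt)$ and $(p,pt,px)$ are regular systems of parameters of $\mathcal B$ and $\mathcal X$ at the image of $y$ and at $y$. The completed local ring $W[[pt,px]]$ lies in the Tate algebra $\cT=W\langle t,x\rangle$. So $K$ embeds in the fraction field $M$ of $\cT$. We call this a \emph{chart}, and write $v$ for the Gauss valuation of $M$, with $v(p)=1$.

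A finite index subgroup of $\Gamma$ acts trivially on $\mathcal O_y/\m_y^2$. Its elements extend to automorphisms of $\cT$ which fix $W$ and $t$ and are congruent to the identity modulo $p$. We call such automorphisms \emph{analytic} in the chart. For analytic $a$, the operator $\xi_a=\log a$ is a derivation in $p\sum_i\cT\,\partial/\partial x_i$. The map $\tau\mapsto\exp(\tau\xi_a)$ is the Tate-analytic flow through $a$ (see \cite[\S3]{Abb}), and products are given by the Baker--Campbell--Hausdorff formula. If $\Gamma$ is analytic and nilpotent, the $\Q$-span of the $\xi_a$ is its Mal'cev Lie algebra.

\begin{lem}\label{EllDl}
Let $\Gamma$ be a solvable group of analytic automorphisms, and $\mathfrak l(\Gamma)$ the closed $\Q_p$-span of the $\xi_a$, $a\in\Gamma$. Then $\mathfrak l(\Gamma)$ is a Lie algebra and $\dl(\Gamma)=\vdl(\Gamma)=\ell(\Gamma)=\dl\mathfrak l(\Gamma)$.
\end{lem}

\begin{proof}
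We have $[\xi_a,\xi_b]=\lim_j p^{-2j}\xi_{[a^{p^j},b^{p^j}]}$. So $\mathfrak l(\Gamma)$ is a Lie algebra, and $\mathfrak l(\Gamma)'\subset\mathfrak l(\Gamma_1)$ if $\Gamma/\Gamma_1$ is abelian. If $\Gamma/\Gamma_1$ is torsion, then $\mathfrak l(\Gamma)=\mathfrak l(\Gamma_1)$. Hence $\dl\mathfrak l(\Gamma)\leq\ell(\Gamma)\leq\vdl(\Gamma)\leq\dl(\Gamma)$. By the Baker--Campbell--Hausdorff formula, $\mathfrak l(\Gamma')$ lies in the closure of $\mathfrak l(\Gamma)'$. This gives $\dl(\Gamma)\leq\dl\mathfrak l(\Gamma)$.
\end{proof}

The next lemma is a form of the argument of Epstein and Thurston \cite{ET}.

\begin{lem}\label{RankDrop}
Let $\n\neq0$ be a nilpotent $\Q$-Lie algebra contained in $\sum_iM\,\partial/\partial x_i$. Then $\dim_MM\n'<\dim_MM\n$.
\end{lem}

\begin{proof}
Let $U$ be maximal among the proper $M$-subspaces of $M\n$ spanned by an ideal of $\n$. Then $[\n,U]\subset U$, and $I=\n\cap U$ is an ideal. Choose $\zeta\in\n\setminus I$ central modulo $I$. By maximality $M\n=M\zeta\oplus U$. Write $\eta\in\n$ as $\varphi\zeta+u$ with $u\in U$. For every $\eta_1\in\n$ we have $[\eta_1,\eta]\equiv\eta_1(\varphi)\zeta \pmod U$. This bracket lies in $U$ when $\eta_1\in I\cup\{\zeta\}$, so these elements kill $\varphi$. They span $M\n$, so every $\eta_1$ kills $\varphi$. Thus $\n'\subset U$.
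\end{proof}

With Proposition \ref{Periodic}(2), we recover Golota's extension of Theorem \ref{Abboud}.

\begin{cor}[\cite{Gol}]\label{Nilp}
A finitely generated nilpotent subgroup of $\Aut(K/\k_0)$ has $\vdl\leq n$.
\end{cor}

\section{Abelian groups of large rank}\label{SecAb}

In this section $A\simeq\Z^r$ is written additively, with its $\ell^1$-norm $|a|$.

\subsection{A growth estimate}

Let $\R[A]$ have basis $(H_a)_{a\in A}$, and let $\cP$ be the cone of nonzero combinations with nonnegative coefficients. Call a symmetric $d$-linear form $\Omega$ on $\R[A]$ \emph{Ptolemaic} if it is positive on $\cP^d$ and if, when $d\geq2$, each form $q=\Omega(\cdot,\cdot,z)$ with $z\in\cP^{d-2}$ satisfies
\begin{equation}\label{Ptolemy}
\sqrt{q(u,u')q(w,\theta)}\leq\sqrt{q(u,w)q(u',\theta)}+\sqrt{q(u',w)q(u,\theta)}\qquad(u,u',w,\theta\in\cP).
\end{equation}
This inequality holds if $q$ has at most one positive eigenvalue. Indeed, scale $u,u',w$ so that their products with $\theta$ equal $1$. On $\theta^\perp$ the form $-q$ is the square of a seminorm, and $2q(u,u')=q(u,u)+q(u',u')+\|u-u'\|^2$. So \eqref{Ptolemy} follows from Minkowski's inequality.

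Taking $\theta=w$ gives $q(u,u')q(w,w)\leq4q(u,w)q(u',w)$. Changing one argument at a time, we see that for all $y,y'\in\cP^{d-1}$ there is a constant $C$ with
\begin{equation}\label{Compare}
\Omega(u,y)\leq C\,\Omega(u,y')\quad\text{for all }u\in\cP.
\end{equation}

\begin{prop}\label{Growth}
Let $\Omega$ be Ptolemaic of degree $d$, and suppose that translation by $a\in A$ multiplies $\Omega$ by $e^{\chi_0(a)}$. There is a homomorphism $\chi\colon A\to\R^d$, with first coordinate $\chi_0$, such that for every $c>0$ there is a constant $C$ with
\[ \Omega(H_a,H_0^{d-1})\leq C(1+|a|)^{2d-2}\quad\text{whenever }\|\chi(a)\|\leq c. \]
\end{prop}

\begin{proof}
The case $d=1$ is clear, so let $d\geq2$. Consider the forms $\Omega(\theta,\cdot)/\Omega(\theta,H_0^{d-1})$ with $\theta\in\cP$, and their closure for pointwise convergence. By \eqref{Compare}, this closure is a compact convex set of Ptolemaic forms of degree $d-1$. The group $A$ acts on it continuously, by translation followed by normalization. By the Schauder--Tychonoff theorem, the first generator of $A$ has an eigenvector in it. The eigenvectors with a given eigenvalue form a compact convex set stable under $A$, so we can repeat. We obtain $\Omega'$ in this closure which is multiplied by $e^{\chi_1(a)}$ under translation by $a$. Let $\chi'$ be given by induction for $\Omega'$, and put $\chi=(\chi_0,\chi')$.

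For $y\in\cP^{d-1}$ put $\psi(y)=(\Omega(H_0,y)/\Omega'(y))^{1/2}$. Passing to the limit on $\theta$ in \eqref{Ptolemy} gives, for $u,w\in\cP$ and $z\in\cP^{d-2}$,
\[ \psi(u,z)\leq\psi(w,z)+\left(\frac{\Omega(u,w,z)\,\Omega'(H_0,z)}{\Omega'(u,z)\,\Omega'(w,z)}\right)^{1/2}. \]
Let $\chi(b)$ stay in a bounded set, and let $\pm s$ be a basis vector of $A$. Suppose that $u$, $w$ and the entries of $z$ belong to $\{H_b,H_{b+s}\}$. Translating by $-b$, we see that $\Omega(u,w,z)$, $\Omega'(u,z)$ and $\Omega'(w,z)$ lie between two positive constants. By \eqref{Compare} and induction,
\[ \Omega'(H_0,z)\leq C\,\Omega'(H_{-b},H_0^{d-2})\leq C'(1+|b|)^{2d-4}. \]
Changing the $d-1$ entries one at a time, we get $\psi(H_{b+s}^{d-1})\leq\psi(H_b^{d-1})+C''(1+|b|)^{d-2}$.

If $\|\chi(a)\|\leq c$, join $0$ to $-a$ by a lattice path of length $|a|$ at bounded distance from the segment. Then $\chi$ is bounded along the path, and summing gives $\psi(H_{-a}^{d-1})=O((1+|a|)^{d-1})$. Finally, $\psi(H_{-a}^{d-1})^2=e^{\chi_1(a)-\chi_0(a)}\Omega(H_a,H_0^{d-1})$.
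\end{proof}

\subsection{Algebraicity of $p$-adic orbits}

Let $K$, $\k_0$ and $n$ be as in Section \ref{SecPadic}, and put $\kappa(n)=2n^3+n+2$.

\begin{prop}\label{Algebraic}
Let $A\subset\Aut(K/\k_0)$ be analytic in a chart. Suppose that every subgroup $B$ with $o(B)<o(A)$ has corank at least $\kappa(n)$. Then the $M$-span of the $\xi_a$, $a\in A$, has dimension $o(A)$.
\end{prop}

\begin{proof}
Let $s$ be this dimension. The $\xi_a$ kill $K^A$, so $s\leq o(A)$. Suppose $s<o(A)$; then $s\geq1$. After renumbering, $x_1,\dots,x_{s+1}$ are algebraically independent over $K^A$. An element of $K$ algebraic over $K^A$ has a finite orbit, so it is killed by the $\xi_a$. Hence $K^A$ is algebraically closed in $K$. Below, $L$ is a large integer, and the constants $c,C>0$ do not depend on $L$.

\smallskip
{\sl Step 1. Many elements of small height.--} We work with Hermitian line bundles on sufficiently high projective models of $K$ over $\Z$. Let $\overline E$ and $\overline L_a$ be the pull-backs of $\mathcal O(1)$, with its Fubini--Study metric, by $(1:t_1:\dots:t_e)$ and by $(1:a(x_1):\dots:a(x_n))$. Let $\overline H_a$ be $\overline L_a$ with its metric divided by $2$. All these bundles are nef. Define a form of degree $n+1$ by the arithmetic intersection numbers
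\[ \Omega(H_{a_0},\dots,H_{a_n})=\overline H_{a_0}\cdots\overline H_{a_n}\cdot\overline E^{\,e}. \]
It is $A$-invariant, since $A$ fixes $t$. The rescaling of the metric shows that this number is at least $\log2$ times the geometric intersection number $(L_{a_1}\cdots L_{a_n})$ over $\k_0$, which is positive.

The arithmetic Hodge index theorem \cite[Theorem 1.3]{YZ} states the following. On a normal projective variety of dimension $m$ over a number field, let $\overline N_1,\dots,\overline N_{m-1}$ be nef with big generic fibres. If $N\cdot N_1\cdots N_{m-1}=0$, then $\overline N^2\cdot\overline N_1\cdots\overline N_{m-1}\leq0$. So the corresponding quadratic form has at most one positive eigenvalue. By continuity this remains true without bigness. Hence $\Omega$ is Ptolemaic.

Let $X$ be the normalization of $\PP^n_{\k_0}$ in $K$, polarized by $L_0$. Put $\deg(a)=(L_a\cdot L_0^{n-1})$ and $\delta(a)=\Omega(H_a,H_0^n)$, so that $\deg(a)\leq\delta(a)/\log 2$. With $\chi$ as in Proposition \ref{Growth}, put
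\[ S=\{a\in A:\ |a|\leq L,\ \|\chi(a)\|\leq1\},\qquad S_j=S+\dots+S\ \ (j\text{ terms}),\qquad S_0=\{0\}. \]
The pigeonhole principle and Proposition \ref{Growth} give
\begin{equation}\label{Small}
|S|\geq cL^{r-n-1},\qquad \delta(a)\leq CL^{2n}\quad(a\in S_n).
\end{equation}

{\sl Step 2. An auxiliary polynomial.--} Let $f_1,\dots,f_Q$ be the monomials of degree $\leq\mu$ in $x_1,\dots,x_{s+1}$, so that $Q\asymp\mu^{s+1}$. For $a_1,\dots,a_Q\in S_n$ put $\Delta=\det(a_i(f_l))\in K$.

Among the vector fields of a basis of $A$, choose $\eta_1,\dots,\eta_s$ whose exterior product has maximal Gauss norm. By Cramer's rule, $\xi_a=\sum_j\varphi_j(a)\eta_j$ with $v(\varphi_j(a))\geq0$ for all $a\in A$. Since the $\xi_a$ commute, every $\eta_i$ kills every $\varphi_j(a)$. In the completion of $M$ we therefore have
\[ a(f_l)=\sum_{\alpha\in\Z_{\geq0}^s}\varphi(a)^\alpha\,\frac{\eta^\alpha(f_l)}{\alpha!},\qquad v\left(\frac{\eta^\alpha(f_l)}{\alpha!}\right)\geq|\alpha|-\frac{|\alpha|}{p-1}\geq\frac{|\alpha|}2. \]
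In the Cauchy--Binet expansion of $\Delta$, each term involves $Q$ distinct multi-indices $\alpha$. Hence
\begin{equation}\label{Lower}
v(\Delta)\geq cQ^{1+1/s}\geq c'Q\mu^{1+1/s}.
\end{equation}

Suppose $\Delta\neq0$. It defines a section of $\mu\sum_i\overline L_{a_i}$ of supremum norm at most $Q!$. The valuation $v|_K$ extends the Gauss valuation of $\Q(t,x)$. So it is the order of vanishing along a prime divisor which is generically finite over $(\PP^e\times\PP^n)_{\F_p}$. The divisor of our section is effective and contains this prime divisor with multiplicity $v(\Delta)$. Intersecting with $\overline H_0^{\,n}\cdot\overline E^{\,e}$, we get
\[ v(\Delta)\log p\leq\mu\sum_i\delta(a_i)+C\log Q!\leq C'Q\mu L^{2n}. \]
This contradicts \eqref{Lower} for $\mu=\lceil C_1L^{2ns}\rceil$ with $C_1$ large. For this $\mu$, all the determinants $\Delta$ vanish. So there is a nonzero polynomial $\Phi$ of degree $\leq\mu$, with coefficients in $K$, such that
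\[ \Phi(a(x_1),\dots,a(x_{s+1}))=0\quad\text{for all }a\in S_n. \]

{\sl Step 3. A zero estimate.--} Extend scalars to an algebraic closure $\overline K$ of $K$, and regard the coefficients of $\Phi$ as constants. The embedding $b\colon K\to\overline K$ defines a point $P_b\in X(\overline K)$ above the generic point of $X$. Every $a\in A$ is a local isomorphism at $P_b$ and sends it to $P_{a+b}$. So $A$ acts on the irreducible subvarieties that contain some $P_b$. Let $V$ be the closure of the fibre through $P_0$ of the rational map defined by $K^A$. It is irreducible of dimension $o(A)$, is $A$-stable, and contains all the $P_b$.

Let $\Phi_a$ be the rational function $\Phi(a(x_1),\dots,a(x_{s+1}))$ on $X_{\overline K}$. Then $\Phi_a(P_b)=0$ if $a+b\in S_n$, and $\Phi_0$ is not identically zero on $V$. The common polar divisor of the $a(x_i)$ has degree $\deg(a)$. Let $g_a$ be an equation of its push-forward to $\PP^n_{\k_0}$; it vanishes at no $P_b$. For $a\in S_n$, the product $g_a^\mu\Phi_a$ is a section of a multiple $\mu\deg(a)L_0$, with $\mu\deg(a)\leq CL^{2n^2}$.

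For $0\leq j\leq n$, let $Z_j\subset V$ be the common zero set of these sections for $a\in S_j$. By B\'ezout's theorem, $Z_j$ has at most $CL^{2n^3}$ irreducible components. It contains $P_b$ for $b\in S_{n-j}$; let $d_j$ be the maximum of its local dimensions at these points. Since $n>\dim V-1\geq d_0\geq\dots\geq d_n\geq0$ or $n=\dim V>d_0$, the $n+1$ integers $d_j$ lie in $[0,n-1]$, and $d_j=d_{j+1}$ for some $j<n$.

Let $Y$ be a component of $Z_{j+1}$ of dimension $d_j$ through a point $P_b$ with $b\in S_{n-j-1}$. For $a\in S$, the translate $aY$ lies in $Z_j$ and contains $P_{a+b}$, so it is a component of $Z_j$. Thus $S$ meets at most $CL^{2n^3}$ cosets of the stabilizer $B$ of $Y$. Since $Y$ contains the $B$-orbit of $P_b$, we have $o(B)\leq\dim Y<o(A)$. So $B$ has rank $\leq r-\kappa(n)$, and each of its cosets has at most $(2L+1)^{r-\kappa(n)}$ elements in $S$. We get $|S|\leq CL^{r-n-2}$, which contradicts \eqref{Small}.
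\end{proof}

\subsection{Relatively bounded subgroups}

\begin{thm}\label{LargeRank}
There is an integer $R(n)$ such that, if $\dim X=n$, every free abelian subgroup $A\subset\Bir(X)$ of finite rank has a relatively bounded subgroup of corank at most $R(n)$.
\end{thm}

\begin{proof}
We may assume that $K$ is finitely generated over $\Q$. Put $\kappa_1=(2n+1)\kappa(2n)$, and let $B_1\subset A$ maximize $\rk(B)-\kappa_1o(B)$. Then $B_1$ has corank $\leq n\kappa_1$, and every subgroup $B\subset B_1$ with $o(B)<o(B_1)$ has corank $\geq\kappa_1$ in $B_1$. We may assume $m=o(B_1)\geq1$. Passing to a finite index subgroup, we may assume that $F=K^{B_1}$ is algebraically closed in $K$. By Proposition \ref{Periodic}, we may also assume that $B_1$ is analytic in a chart $(t,x)$ over $F$, at a point $y$ of a model $\mathcal X\to\mathcal B$ of $K/F$.

By Proposition \ref{Algebraic}, we can write $\xi_a=\sum_{j=1}^m\varphi_j(a)\eta_j$ for $a\in B_1$, where the $\eta_j$ are among the $\xi_a$ and span all the $\partial/\partial x_i$. The $\varphi_j(a)$ are killed by the $\eta_i$, so they depend only on $t$.

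Let $V$ be a projective model of $K$ over $F$, and let $B_1$ act diagonally on $V\times_FV$. Write $o_2$ for the invariant $o$ of this action. The diagonal point above $y$ in $\mathcal X\times_{\mathcal B}\mathcal X$ gives a chart $(t,x',x'')$. In it, the vector field of $a$ is $\sum_j\varphi_j(a)(\eta_j'+\eta_j'')$. So these vector fields span a space of dimension at most $m$. Let $B\subset B_1$ maximize $\rk-\kappa(2n)o_2$. Proposition \ref{Algebraic} gives $o_2(B)\leq m$. The corank of $B$ in $B_1$ is at most $2n\kappa(2n)<\kappa_1$, so $K^B=F$.

Let $\pi$ be a rational map on $V\times V$ defined by the field of $B$-invariants. Let $U$ be a dense open set on which $\pi$ is a morphism with fibres of dimension $\leq m$. Call $b\in B$ \emph{good} if its graph meets $U$. The graph is $B$-equivariantly birational to $V$ and $K^B=F$, so $\pi$ is constant on it. It is therefore the closure of a component of a fibre of $\pi|_U$. Hence good elements have bounded degree.

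By Artin's lemma, the union of the graphs of the elements of $B$ is dense in $V\times V$. Given $b\in B$, the graph of some $b'$ thus meets $U\cap(\mathrm{id}\times b)^{-1}U$. Then $b'$ and $b+b'$ are good, so $b$ has bounded degree as well. We can take $R(n)=(n+1)\kappa_1$.
\end{proof}

\section{The structure of solvable groups}\label{SecStr}

We return to $K=\k(X)$ with $\k$ algebraically closed, and fix a solvable group $G\subset\Aut(K/\k)$.

\subsection{Torsor structures}

\begin{dfn}\label{DefTorsor}
A \emph{torsor structure} for $G$ consists of a $G$-stable field $F$ with $\k\subset F\subset K$, a connected commutative algebraic group $J$ over $F$ of dimension $s\geq1$, and a $J$-torsor $V$ with $F(V)=K$, such that:
\begin{enumerate}
\item[(i)] $G$ acts on $V$ by semilinear automorphisms which normalize $J$;
\item[(ii)] no nonempty finite set of prime divisors of $V$ is $G$-stable.
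\end{enumerate}
\end{dfn}

\begin{lem}\label{Family}
Let $\mathcal F$ be a nonempty family of infinite abelian subgroups of $G$, each with a relatively bounded subgroup of finite index. Suppose that $o(B_1\cap B_2)=o(B_1)$ for all $B_1,B_2\in\mathcal F$, and that for every $g\in G$ there is $B\in\mathcal F$ with $gBg^{-1}\in\mathcal F$. Then $G$ has a torsor structure.
\end{lem}

\begin{proof}
The algebraic closure $F$ of $K^B$ in $K$ does not depend on $B\in\mathcal F$, so it is $G$-stable. Fix $B_0\in\mathcal F$. A finite index subgroup $B_0^*$ fixes $F$, has bounded degree over $F$, and has no nonconstant invariant in $K\otimes_F\overline F$. By Weil's regularization theorem, a group of bounded degree is birationally conjugate to a subgroup of an algebraic group acting regularly (see \cite{Yang}). The Zariski closure $\overline J$ of $B_0^*$ is commutative. By Rosenlicht's theorem it has an open orbit, on which it acts simply transitively. So $\overline J$ is connected, $K\otimes_F\overline F$ is its function field, and $B_0^*$ is a dense group of translations.

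Let $g$ be a semilinear birational transformation of $\overline J$ that conjugates one dense group of translations onto another. The locus where $g$ is a local isomorphism is stable under a dense group of translations, so it is all of $\overline J$. The same holds for $g^{-1}$. Moreover, $g(u+b)-g(u)$ is independent of $u$ for a dense set of $b$, hence for all $b$. So $g$ is an automorphism normalizing the translations. If $g$ is $\overline F$-linear and centralizes a dense group of translations, it is itself a translation.

For $B\in\mathcal F$, the group $B\cap B_0^*$ has no nonconstant invariant, so it is dense. Hence the subgroup of $B$ fixing $F$ is a dense group of translations. The previous paragraph now applies to the elements of $\mathrm{Gal}(\overline F/F)$ and to the extensions to $K\otimes_F\overline F$ of the elements of $G$. Galois descent gives $J$ and $V$ satisfying (i). Condition (ii) holds because $G\cap J(F)$ is dense in $J$.
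\end{proof}

\begin{prop}\label{Infinite}
Suppose that $G$ has a normal subgroup $\widetilde A$ whose finitely generated subgroups are virtually abelian and have unbounded rank. Then $G$ has a torsor structure.
\end{prop}

\begin{proof}
For a finitely generated $A\subset\widetilde A$, let $m_j(A)$ be the least value of $o(B)$ over the free abelian subgroups $B\subset A$ of corank $\leq j$. Put $m_j=\max_Am_j(A)$. This sequence is non-increasing and positive. Let $m=m_{j_0}$ be its minimum, put $j=j_0+R(n)$, and choose $A_0$ with $m_{2j}(A_0)=m$.

Let $\mathcal F$ consist of the relatively bounded free abelian groups $B$ with $o(B)\leq m$ that have corank $\leq j$ in some finitely generated $A$ with $A_0\subset A\subset\widetilde A$. By Theorem \ref{LargeRank}, every such $A$ contains such a subgroup. If $B_1,B_2\in\mathcal F$, then $B_1\cap B_2\cap A_0$ has corank $\leq2j$ in $A_0$, so $o(B_1\cap B_2)=o(B_1)=m$. Given $g\in G$, choose $A$ containing $A_0$ and $g^{-1}A_0g$; the corresponding $B$ satisfies $gBg^{-1}\in\mathcal F$. So Lemma \ref{Family} applies.
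\end{proof}

Given a torsor structure, let $G_0$ be the kernel of the action of $G$ on $F$, and $\Lambda$ its image in $\Aut(J)\subset\GL(\Lie J)$. The kernel of $G_0\to\Lambda$ consists of translations. Let $\Lambda^0$ be the intersection of $\Lambda$ with the identity component of its Zariski closure. It has finite index in $\Lambda$ and is normalized by $G$.

\begin{lem}\label{Minimal}
If the torsor structure is chosen with $s$ minimal, then $J$ is a vector group, a torus or an abelian variety, and $\Lambda^0$ is abelian.
\end{lem}

\begin{proof}
Let $J_1\neq0$ be a connected $F$-subgroup of $J$ normalized by $G$. The generic fibre of $V\to V/J_1$ is a torsor structure, because its prime divisors are prime divisors of $V$. So $J_1=J$. Applying this to the largest unipotent subgroup and the largest torus of $J$ gives the first claim. By the Lie--Kolchin theorem, $(\Lambda^0)'$ is unipotent, so it fixes a nonzero vector of $\Lie J$. The identity component of its fixed subgroup in $J$ is then nonzero, hence equal to $J$. Thus $(\Lambda^0)'=1$.
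\end{proof}

\subsection{Proof of Theorem \ref{ThmC}}

Suppose that $G$ has no torsor structure. The group $T$ is locally finite. By Theorem \ref{Finite}(1), it meets every finitely generated subgroup of $G$ in a finite group. This has two consequences. First, every finitely generated nilpotent subgroup of $G/T$ has a finite index subgroup that lifts isomorphically to $G$. Second, Proposition \ref{Infinite}, applied to preimages, shows that the abelian normal subgroups of $G/T$ have finite rank.

Like every solvable group, $G/T$ has a normal subgroup $N$ of nilpotency class $\leq2$ which contains its own centralizer. (Take a maximal abelian normal subgroup $A$, and take $N$ maximal among the normal subgroups which contain and centralize $A$ and have $N/A$ abelian.) The group $N$ is torsion-free, and its centre $Z(N)$ has finite rank $\rho$.

We claim that $N$ has finite rank. Let $H\subset N$ be finitely generated, with Mal'cev Lie algebra $\h$. By Proposition \ref{Periodic}, we may view $\h$ as a Lie algebra of vector fields in a chart. Let $E$ be the fraction field of $W$. Since $\h'$ is countable, Baire's theorem gives a point $u\in W^{e+n}$ and a linear form on $E^n$ such that evaluation at $u$ followed by this form is an injective $\Q$-linear map $\lambda\colon\h'\to E$. The bracket of two vector fields at $u$ depends only on their values and first $x$-derivatives at $u$. So the alternating form $\lambda([\cdot,\cdot])$ on $\h\otimes_\Q E$ has rank $\leq n+n^2$.

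The same bound holds for the conjugates of $\lambda$ under $\Aut(\overline E/\Q)$. Their span is defined over $\Q$, and it has zero annihilator in $\h'$ because $\lambda$ is injective. So they contain a basis of the dual of $\h'\otimes\overline E$, which has dimension $\leq\rho$. Therefore the centre of $\h$ has codimension $\leq\rho(n+n^2)$. Finitely many elements of $N$ that are independent modulo $Z(N)$ remain independent modulo $Z(H)$ for $H$ large enough. So $N/Z(N)$ has finite rank, and the claim follows.

Now $G/T$ acts on the finite-dimensional Mal'cev Lie algebra of $N$, with kernel $Z(N)$. Let $G_1\subset G$ be the preimage of the identity component of the Zariski closure of the image. By the Lie--Kolchin theorem, $D=(G_1/T)'$ acts unipotently. So $D$ is an extension of a unipotent group of rational matrices by a subgroup of $Z(N)$ on which it acts unipotently. Hence $D$ is torsion-free and nilpotent of finite rank. Corollary \ref{Nilp}, applied to a lift of a finitely generated subgroup of full rank, gives $\dl(D)\leq n$. \qed

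\subsection{Nilpotent groups of maximal derived length}

For Theorem \ref{ThmA} we need to exclude the case $\dl(D)=n$. We use two results on a birational transformation $f$ of a complex projective variety.
\begin{itemize}
\item On a surface, if $\deg(f^j)$ is unbounded and grows subexponentially, then $f$ preserves a unique fibration in curves \cite[Theorem 0.2]{DF}.
\item In any dimension, if infinitely many hypersurfaces are equal to their strict transforms by $f$, then $f$ has a nonconstant invariant rational function \cite{Can,BMT}.
\end{itemize}

\begin{lem}\label{Extremal}
Let $K$, $\k_0$ and $n$ be as in Section \ref{SecPadic}. Let $\Gamma\subset\Aut(K/\k_0)$ be finitely generated, torsion-free, nilpotent and regularly induced, with $\dl(\Gamma)=n$. Then $B=\Gamma^{(n-1)}\cap Z(\Gamma)$ has a relatively bounded subgroup of finite index.
\end{lem}

\begin{proof}
We may replace $\Gamma$ by any subgroup of finite index. We argue by induction on $n$; for $n=1$ all degrees equal $1$.

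Suppose that $\Gamma$ preserves a field $\k_1\supset\k_0$ with $0<s=\trdeg(K/\k_1)<n$. We may take $\k_1$ algebraically closed in $K$. By Corollary \ref{Nilp}, we may assume that $\Gamma^{(n-s)}$ fixes $\k_1$. This group has derived length $s$, and the induction hypothesis over $\k_1$ concludes. So it suffices to find such a field.

Let $n=2$. For $f\in B\subset\Gamma'$, the word length of $f^j$ in $\Gamma$ is $o(j)$. So $\deg(f^j)$ grows subexponentially. If it is bounded for every $f\in B$, the finitely generated abelian group $B$ has bounded degree. Otherwise some $f\in B$ preserves a unique fibration. By uniqueness this fibration is defined over $\k_0$ and is $\Gamma$-invariant, which gives $\k_1$.

Let $n\geq3$. By Proposition \ref{Periodic}(1), we may assume that $\Gamma$ is analytic in a chart with $W=\Z_p$. Let $\n$ be its Mal'cev Lie algebra and $\h=\n^{(n-2)}\subset\n'$. By Lemma \ref{RankDrop}, the non-abelian algebra $\h$ spans an $M$-space of dimension $2$. Its centre $Z(\h)$ spans a line. Otherwise the elements of $\h$ would be combinations of central elements with coefficients killed by $MZ(\h)\supset\h$, and $\h$ would be abelian.

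Put $\h_0=\h$ and $\h_{i+1}=[\n,\h_i]$, and let $\h_c$ be the last nonzero term. Then $c\geq1$ and $[\n',\h_{c-1}]\subset\h_{c+1}=0$, so $\h_{c-1}\subset Z(\h)$. After multiplying by integers, we find $f,g\in\Gamma$ and $\zeta\in\n$ with
\[ \xi_g\in\h_{c-1},\qquad \xi_f=[\zeta,\xi_g]\neq0. \]
The element $f$ is central in $\Gamma$, and $\xi_g=\varphi\,\xi_f$ for some $\varphi\in M$. Taking brackets gives $\xi_f(\varphi)=0$ and $\zeta(\varphi)=1$.

Choose a very general point $(t^0,x^0)\in\Z_p^{e+n}$. Then $t^0$ defines an embedding $\k_0\subset\Q_p$, and $\{t^0\}\times\Z_p^n$ is an open subset of $X(\Q_p)$. On a small polydisc around $x^0$, the function $\varphi$ is one of the coordinates of an analytic coordinate system. For every rational number $i/j$ close to $\varphi(t^0,x^0)$, let $\Sigma$ be the level set $\varphi=i/j$ in this polydisc.

The element $g^jf^{-i}$ has vector field $(j\varphi-i)\xi_f$. So it is nontrivial and fixes $\Sigma$ pointwise. The Zariski closure $Y$ of $\Sigma$ is therefore an irreducible hypersurface. The flow of $\xi_f$ preserves $\Sigma$ for small times. By Strassman's theorem, it sends $\Sigma$ into $Y$ for all times in $\Z_p$. So $Y$ is $f$-invariant. Again by Strassman's theorem, a given hypersurface contains only finitely many of these level sets. Thus $f$ has infinitely many invariant hypersurfaces, hence a nonconstant invariant function. Since $f$ is central and of infinite order, we can take $\k_1=K^{\langle f\rangle}$.
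\end{proof}

\begin{cor}\label{NoTorsor}
Let $n\geq1$. Suppose that $G$ is induced by a group of automorphisms of a variety dominating $X$, and that $G$ has no torsor structure. Then $\ell(G)\leq n$.
\end{cor}

\begin{proof}
With $D$ as in Theorem \ref{ThmC}, we must show $\dl(D)<n$. Let $\Gamma\subset G$ be an isomorphic lift of a finitely generated subgroup of $D$ of full rank. For $g\in G$, the group generated by $\Gamma$ and $g\Gamma g^{-1}$ is finite-by-nilpotent and has the same rank as $\Gamma$. So $\Gamma$ is commensurable with its conjugates. If $\dl(D)=n$, the same holds for the infinite group $B=\Gamma^{(n-1)}\cap Z(\Gamma)$. By Lemma \ref{Extremal}, the conjugates of $B$ then satisfy the hypotheses of Lemma \ref{Family}. This is a contradiction.
\end{proof}

\section{Bounds on the virtual derived length}\label{SecBounds}

\subsection{Proof of Theorem \ref{ThmB}}

\begin{lem}\label{Torsion}
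Let $T$ be a torsion normal subgroup of a solvable group $G\subset\Bir(X)$. Some finite index subgroup $G_2\subset G$ satisfies $\dl(G_2\cap T)\leq2$. In the situation of Theorem \ref{Finite}(3), we can make $G_2\cap T$ abelian.
\end{lem}

\begin{proof}
Let $T_1$ be generated by the $c(X)!$-th powers in $T$. By Theorem \ref{Finite}, it is nilpotent of class $\leq2$, and abelian in case (3). The finitely generated subgroups of $T$ are generated by $c(X)$ elements. So $T/T_1$, which is solvable of finite exponent, is finite. For the same reason, the $m$-torsion subgroup $A[m]$ of $A=T_1/T_1'$ is finite for every $m$.

Let $C$ be the centralizer of $A$ in $T/T_1'$. As $A$ has finite index, $C$ is the centralizer of $A[m]$ for all sufficiently divisible $m$. Each coset of $A$ in $C$ has finitely many elements of order dividing $m$, and has at least one if $m$ is divisible enough. These elements generate a finite group $C_m$, normalized by $G$, with $A[m]\subset C_m$ and $C=AC_m$. Let $G_2$ be the kernel of the action of $G$ on $C_m$. The image of $G_2\cap T$ in $T/T_1'$ lies in $C$ and is central there. Hence $(G_2\cap T)'\subset T_1'$.
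\end{proof}

We prove Theorem \ref{ThmB} by induction on $n$. The case $n=0$ is trivial. For $n=1$, the group $G$ is virtually abelian or virtually contained in a Borel subgroup of $\PGL_2(\k)$. Let $n\geq2$.

Suppose that $G$ has a torsor structure, and take $s$ minimal. By induction, $\vdl(G/G_0)\leq2(n-s)$. If $s=1$, then $\Lambda$ is abelian and $\dl(G_0)\leq2$. If $s\geq2$, replace $G$ by the kernel of its action on the finite group $\Lambda/\Lambda^0$. The image of $G_0$ in this finite group becomes central, so Lemma \ref{Minimal} gives $\dl(G_0)\leq3\leq2s$. In both cases $\vdl(G)\leq2n$.

Suppose that $G$ has no torsor structure. Theorem \ref{ThmC} and Lemma \ref{Torsion} give $\vdl(G)\leq n+3$, which suffices for $n\geq3$. For $n=2$ they give $\vdl(G)\leq4$, unless $X$ is birational to $E\times\PP^1$ with $E$ elliptic. In that case $G$ acts on $E$ through a virtually abelian group. The kernel is a solvable subgroup of $\PGL_2(\k(E))$, so it has derived length $\leq3$. Again $\vdl(G)\leq4$. Optimality is proved in \S\ref{SecOpt}. \qed

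\subsection{Proof of Theorem \ref{ThmA}}

To gain one step at each stage of the induction, we let the group act on line bundles as well as on the base.

\begin{prop}\label{Lines}
Let $G$ be a virtually solvable group of automorphisms of an irreducible variety $Z$. Let $K$ be a $G$-stable field with $\k\subset K\subset\k(Z)$ and $\trdeg(K/\k)=n$. Let $L_1,\dots,L_j\subset\k(Z)$ be $G$-stable one-dimensional $K$-subspaces. Then the group $\overline G$ of permutations of $K\cup L_1\cup\dots\cup L_j$ induced by $G$ satisfies $\ell(\overline G)\leq n+1$.
\end{prop}

\begin{proof}
We may assume $Z$ normal and $G$ solvable, and we may pass to finite index subgroups. Let $G_K$ be the image of $G$ in $\Aut(K)$. The kernel of $\overline G\to G_K$ lies in $(K^\times)^j$, so it is abelian. This settles the case $n=0$. By Corollary \ref{NoTorsor}, it also settles the case where $G_K$ has no torsor structure. Otherwise choose a structure $(F,J,V)$ with $s$ minimal. We argue by induction on $n$. It suffices to find a quotient of $G$ with $\ell\leq n-s+1$ whose kernel has image in $\overline G$ with $\ell\leq s$.

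\smallskip
{\sl The $L_i$ define line bundles on $V$.--} For a prime divisor $w$ of $V$, let $\Sigma_w$ be the set of prime divisors $u$ of $Z$ whose valuation restricts on $K$ to a positive multiple $e_uw$ of $w$. It is finite, since its members are zeros of any $f\in K^\times$ with $w(f)>0$. By generic flatness, $\Sigma_w$ is empty for only finitely many $w$. These $w$ form a $G$-stable set, so there are none, by Definition \ref{DefTorsor}(ii).

For $0\neq\sigma\in L_i$ put $w(\sigma)=\min_{u\in\Sigma_w}u(\sigma)/e_u$. Then $w(f\sigma)=w(f)+w(\sigma)$ for $f\in K^\times$, and $w(\sigma)=0$ for almost all $w$. The set of $w$ with $w(\sigma)\notin\Z$ is finite and independent of $\sigma$. It is thus $G$-stable, hence empty. So $\dv(\sigma)=\sum_ww(\sigma)\,w$ is a divisor on $V$ which depends equivariantly on $\sigma$. In other words, $L_i$ is the space of rational sections of a $G$-equivariant line bundle $\mathcal L_i$ on $V$.

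We now go through the three cases of Lemma \ref{Minimal}.

\smallskip
{\sl The group $J$ is an abelian variety.--} We use the action on $F$, which has $\ell\leq n-s+1$ by induction. Consider the automorphisms of $(V,\mathcal L_1,\dots,\mathcal L_j)$ over $F$ that cover translations. They form an algebraic group, which is a central extension of a closed subgroup of $J$ by $\mathbf G_m^j$. Its identity component is commutative, because the commutator is a morphism from a complete connected variety to $\mathbf G_m^j$. The group $\Lambda$ is virtually abelian, and is finite if $s=1$. So the kernel contributes at most $\min(2,s)$.

\smallskip
{\sl The group $J$ is a vector group.--} Here $V\simeq\A^s_F$. Each $L_i$ contains an element $\sigma_i$ with zero divisor, unique up to $F^\times$. So the $F$-lines $F\sigma_i$ are $G$-stable. If $s\geq2$, apply the induction hypothesis to $F$ and these lines. The image of the kernel in $\overline G$ embeds in $G_K$, and is an extension of a subgroup of $\Lambda$ by a group of translations. So it has $\ell\leq2\leq s$.

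If $s=1$, then $K=F(z)$ and $g(z)=\alpha_gz+\beta_g$ with $\alpha_g,\beta_g\in F$. A minimal prime of $\k(Z)\otimes_F\k(Z)$ defines an irreducible subvariety $Z_1\subset Z\times Z$ dominating both factors. It is stable under the diagonal action of a finite index subgroup of $G$. The two pull-backs $z',z''$ of $z$ to $Z_1$ are distinct, and $g(z'-z'')=\alpha_g(z'-z'')$. Apply the induction hypothesis on $Z_1$ to $F$, the lines $F\sigma_i$, and the line $F(z'-z'')$. The kernel fixes the $\sigma_i$ and acts on $V$ by translations, so its image in $\overline G$ is abelian.

\smallskip
{\sl The group $J$ is a torus.--} We first reduce to a split torus. The minimal splitting field $F_1$ of $J$ is Galois over $F$, and is preserved by every extension of an element of $G$ to an algebraic closure of $\k(Z)$. Replace $Z$ by its normalization in $\k(Z)F_1$, and $G$ by the group of all lifts of its elements, which is virtually solvable. Replace $F$, $K$, $L_i$ by $F_1$, $KF_1$, $KF_1L_i$. The new $\overline G$ surjects onto the old one, and the new $\Lambda$ is still virtually abelian.

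Now $V\simeq\mathbf G_{m,F}^s$, with coordinates $z_1,\dots,z_s$. The action on $\mathcal O(V)^\times/F^\times$ gives $\rho\colon G\to\GL_s(\Z)$. Let $G_{00}$ be the subgroup of $\ker\rho$ that fixes $F$. Its image in $G_K$ consists of translations, so its image in $\overline G$ is metabelian.
\begin{itemize}
\item If $s\geq3$, use the action on $F$. The kernel contributes at most $\ell(\Lambda)+2\leq s$.
\item If $s=2$, the virtually solvable group $\rho(G)\subset\GL_2(\Z)$ is virtually cyclic. So $G/G_{00}\subset\Aut(F)\times\GL_2(\Z)$ has $\ell\leq\max(n-1,1)=n-s+1$, and $G_{00}$ contributes at most $2$.
\item If $s=1$, we may assume $\rho$ trivial. Apply the induction hypothesis to $F$ and the line $Fz_1$. The kernel acts trivially on $K$, so its image in $\overline G$ is abelian.
\end{itemize}
This covers all cases.
\end{proof}

Taking $Z=X$, $K=\k(X)$ and no lines, we get $\ell(G)\leq n+1$ for every solvable subgroup $G\subset\Aut(X)$. If $G$ is finitely generated, Proposition \ref{Periodic}(1) shows that a finite index subgroup is analytic in a chart. By Lemma \ref{EllDl}, the derived length of this subgroup is $\ell(G)$. This proves the upper bound in Theorem \ref{ThmA}. \qed

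\subsection{Optimality of Theorems \ref{ThmA} and \ref{ThmB}}\label{SecOpt}

Consider the triangular transformations
\[ x_i\longmapsto(1+3u_i)x_i+3w_i,\qquad u_i,w_i\in\Z[x_1,\dots,x_{i-1}],\quad 1\leq i\leq n. \]
They generate a solvable subgroup $\Gamma_2\subset\Bir(\PP^n_\Q)$. Those with constant $u_i$ generate a subgroup $\Gamma_1\subset\Aut(\A^n_\Q)$. Both groups act on $\Z_3\langle x\rangle$ by automorphisms congruent to the identity modulo $3$. Write $\partial_i=\partial/\partial x_i$ and put
\[ \mathfrak u_n=\sum_i\Q[x_1,\dots,x_{i-1}]\partial_i,\qquad \mathfrak t_n=\mathfrak u_n+\sum_i\Q\,x_i\partial_i,\qquad \mathfrak b_n=\mathfrak u_n+\sum_i\Q[x_1,\dots,x_{i-1}]x_i\partial_i. \]
The logarithms of $x_i\mapsto x_i+3w$ and $x_i\mapsto(1+3^ju)x_i$ are $3w\partial_i$ and $\log(1+3^ju)x_i\partial_i$. Since $3^{-j}\log(1+3^ju)$ tends to $u$, we have $\mathfrak t_n\subset\mathfrak l(\Gamma_1)$ and $\mathfrak b_n\subset\mathfrak l(\Gamma_2)$.

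The operator $[\partial_1,\cdot]$ is surjective on each summand with $i\geq2$ of $\mathfrak u_n$ and of $\mathfrak b_n$, and $\partial_1\in\mathfrak b_n'$. So $\mathfrak u_n'$ contains a copy of $\mathfrak u_{n-1}$, and $\mathfrak b_n^{(2)}$ contains a copy of $\mathfrak b_{n-1}$. Hence $\dl(\mathfrak u_n)\geq n$ and $\dl(\mathfrak b_n)\geq2n$. As $\mathfrak t_n'\supset\mathfrak u_n$, we also have $\dl(\mathfrak t_n)\geq n+1$.

By Lemma \ref{EllDl}, $\dl(\Gamma_1)\geq n+1$ and $\dl(\Gamma_2)\geq2n$. These derived lengths are attained by finitely generated subgroups, and for such subgroups the same lemma gives $\vdl=\dl$. So both bounds are optimal for every $n\geq1$.

\end{document}
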